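\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Fu}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\mf}{\mu_{\mathrm{fin}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Vol}{Vol}
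\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\h}{ht}

\title{2-Selmer groups of hyperelliptic curves through a prescribed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the curves $y^2=x^{2m+1}+a_1x^{2m}+\dots+a_{2m}x+e^2$ of genus $m\ge2$ over $\Q$. Ananth Shankar bounded the average size of the 2-Selmer groups of their Jacobians by 6, when $e$ and all the $a_i$ vary. We prove that the average is exactly 6, and that this already holds for each single value of $e$, uniformly in $e$. The coefficients $a_i$ may range over any box with log-concave side lengths.
\end{abstract}

\section{Introduction}
Orbit counting has bounded the average size of 2-Selmer groups in many families of Jacobians. Manjul Bhargava and Benedict Gross \cite{BG} treat hyperelliptic curves with a marked Weierstrass point, Arul Shankar and Xiaoheng Wang \cite{SW} those with a marked non-Weierstrass point, and Ananth Shankar \cite{Sh} those with one marked point of each kind. The bounds are 3, 6 and 6. Jef Laga \cite{Laga} extends them to all families of type ADE, and Bhargava, Arul Shankar and Wang \cite{BSW2} extend the first two to global fields. In genus at least 2, the matching lower bounds require uniformity estimates, which are conjectured in \cite{Laga} and recorded as unproved in \cite{BSW2}.

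These works let all the coefficients vary, so that the orbits lie in a vector space. Fixing the constant coefficient confines them to a hypersurface. Arul Shankar, Artane Siad and Ashvin Swaminathan \cite{SSS} handle such thin families for cubic polynomials, and hence in genus one. In this paper we fix the constant coefficient in the family of \cite{Sh}, in every genus $m\geq2$, and find the exact average.

Let $m\ge2$ and $n=2m+1$. A hyperelliptic curve of genus $m$ over $\Q$ with a rational Weierstrass point and a rational non-Weierstrass point has an equation
\begin{equation}\label{curve}
y^2=f(x)=x^n+a_1x^{n-1}+\dots+a_{n-1}x+e^2,\qquad a_i\in\Z,\quad e\in\Z_{>0},
\end{equation}
with $f$ separable, in which these points are $\infty$ and $(0,e)$. Let $J_f$ be its Jacobian. Following \cite{Sh}, let $\mathcal B$ consist of those $f$ for which no prime $p$ satisfies both $p^n\mid e$ and $p^{2i}\mid a_i$ for all $i$, and put $\h(f)=\max\{|a_i|^{1/2i},e^{1/n}\}$. By \cite[Theorem 1.1]{Sh}, the average of $\#\Sel_2(J_f)$ over $\mathcal B$ is at most 6. Our first result is the following.

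\begin{Theorem}\label{main}
As $X\to\infty$, the average size of $\Sel_2(J_f)$ over the $f\in\mathcal B$ with $f(0)=e^2$ and $\h(f)\le X$ tends to $6$, uniformly for all integers $e$ with $1\le e\le X^n$.
\end{Theorem}

The range of $e$ is the whole range allowed by the height. We may therefore sum over any set of values of $e$. Together with the inequality $r\le 1+2^r/4$ for integers $r$, this gives

\begin{Corollary}
Let $\mathcal E$ be any nonempty set of positive integers, and order the $f\in\mathcal B$ with $e\in\mathcal E$ by height. The average size of $\Sel_2(J_f)$ is exactly $6$, and the average rank of $J_f(\Q)$ is at most $5/2$.
\end{Corollary}

Taking $\mathcal E=\Z_{>0}$ shows that the bound of \cite{Sh} is attained. One may equally take $\mathcal E=\{1\}$, the primes, or the powers of 2.

The weights in the height are not essential either. Call $(X_1,\dots,X_{n-1};e)$ an \emph{admissible box} if the sequence of positive numbers $X_0=1,X_1,\dots,X_{n-1},X_n=e^2$ satisfies $X_i^2\ge X_{i-1}X_{i+1}$ for $0<i<n$. Put $V=X_1\cdots X_{n-1}$.

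\begin{Theorem}\label{box}
The average size of $\Sel_2(J_f)$ over the polynomials \eqref{curve} with the given $e$ and with $|a_i|\le X_i$ tends to $6$ as $V\to\infty$, uniformly over all admissible boxes. The same holds if $(a_1,\dots,a_{n-1})$ is restricted to a residue class modulo a fixed integer.
\end{Theorem}

For fixed $e$, this includes the ordering by $\max|a_i|$. We do not obtain a power-saving error term.

The second main theorem of \cite{Sh} behaves differently. Let $\Sel_{(1,2)}(f)$ be the intersection of the 2-Selmer groups of the Jacobians of $y^2=f(x)$ and $y^2=xf(x)$, which have the same 2-torsion. Its average size over $\mathcal B$ is 2 \cite[Theorem 1.3]{Sh}. This fails for every individual $e$.

\begin{Theorem}\label{onetwo}
Fix $e$. As $V\to\infty$ through admissible boxes, the limit inferior of the average size of $\Sel_{(1,2)}(f)$ is strictly greater than $2$.
\end{Theorem}

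In \S2 we recall from \cite{Sh} that Selmer elements are orbits of $\SO_n\times\SO_n$ on $n\times n$ matrices of determinant $e$. In \S3 we study these orbits over local fields and over $\Z$. The main point is Proposition \ref{switch}. If $\Z[x]/(f)$ is not maximal at a prime $p\nmid 2e$, global duality produces $\gg\#\Sel_2(J_f)$ orbits that satisfy a condition of codimension two modulo $p$. The principle of exchanging conditions modulo $p^2$ for conditions modulo $p$ comes from \cite{Bh,BSW1}. Our exchange is related to Hecke's theorem that the class of the different is a square.

In \S4 we count integral orbits. As in \cite{SSS}, we combine Bhargava's averaging method with the mixing method of Eskin and McMullen \cite{EM}. Hecke operators, used as in \cite{COU,GMO}, make the count uniform in $e$. To control the cusp for all $n$ and all boxes, we bound each Bruhat cell by one term of the constant term of an Eisenstein series. This leaves an inequality about permutations (Lemma \ref{perm}) in which neither $e$ nor the box appears.

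In \S5 we prove the form of Ekedahl's geometric sieve \cite{Ek,Bh} that we need, uniformly in $e$; for quadrics, such sieves are due to Browning and Heath-Brown \cite{BHB} and to Cao and Huang \cite{CH}. The theorems are proved in \S6.

\section{A representation of $\SO_n\times\SO_n$}
Let $B$ be the $n\times n$ matrix with ones on the antidiagonal and zeros elsewhere. Put $\la u,v\ra=u^tBv$, let $\SO_n$ be the special orthogonal group of this form, and write $A^*=BA^tB$. The group $H=\SO_n\times\SO_n$ acts on the space $W$ of $n\times n$ matrices by $(h_1,h_2)A=h_1Ah_2^{-1}$. It preserves $W_e=\{\det A=e\}$. Put
\[
\gamma_A=-A^*A,\qquad f_A(x)=\det(x-\gamma_A),\qquad S_A=A^tBA=-B\gamma_A.
\]
For $A\in W_e$ we have $f_A(0)=e^2$.

Let $k$ be a field of characteristic not 2, and let $f\in k[x]$ be monic and separable of degree $n$, with $f(0)=e^2\ne0$. Put $L=k[x]/(f)=k[\gamma]$ and $\Delta=J_f[2]$. Then $H^1(k,\Delta)=(L^\times/L^{\times2})_{N=1}$. To a class $\nu$ we attach the form $Q_\nu(u,v)=\Tr_{L/k}(\nu uv/f'(\gamma))$ on $L$. It has the same discriminant as $Q_1$, which is isometric to $\la\ ,\ \ra$. Let $K_f(k)\subset H^1(k,\Delta)$ be the image of $J_f(k)$. The following is proved in \cite[\S\S4--5]{Sh}, building on \cite{BG}.

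\begin{Proposition}\label{param}
\begin{enumerate}
\item[(a)] The $H(k)$-orbits of $A\in W_e(k)$ with $f_A=f$ correspond bijectively to the classes $\nu$ for which $Q_\nu$ and $Q_{-\gamma\nu}$ are split. The correspondence is given by $(k^n,\la\ ,\ \ra,\gamma_A)\cong(L,Q_\nu,\gamma)$. The stabilizer of $A$ is $\Delta$.
\item[(b)] We have $\nu=1$ if and only if there is an $m$-dimensional subspace $Y\subset k^n$ such that $Y$ and $AY$ are isotropic. We have $\nu=-\gamma$ if and only if the same holds for $A^*$. These orbits are called \emph{distinguished}.
\item[(c)] The group $K_f(k)$ contains $-\gamma$, and all its elements give orbits, which are called \emph{soluble}. The scheme of $m$-dimensional subspaces of $k^n\oplus k$ that are isotropic for both $\la u,u\ra$ and $\la Au,Au\ra-z^2$ is smooth of dimension $m$. It has a $k$-point if and only if $A$ is soluble.
\end{enumerate}
\end{Proposition}

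We also use a quadratic form on $H^1(k,\Delta)$, of the kind studied by Poonen and Rains \cite{PR}. Let $\qq(\nu)\in\mathrm{Br}(k)[2]$ be the Clifford invariant of $Q_\nu-Q_1$. It vanishes when $Q_\nu$ is split, and so on $K_f(k)$. Over $\Q_p$ it vanishes only when $Q_\nu$ is split. In the Witt ring, $Q_1-Q_\nu-Q_{\nu'}+Q_{\nu\nu'}$ is the transfer from $L$ of $\la1/f'(\gamma)\ra\la1,-\nu\ra\la1,-\nu'\ra$. The Clifford invariant commutes with transfer \cite{Ar}, so
\begin{equation}\label{polar}
\qq(\nu\nu')-\qq(\nu)-\qq(\nu')=\mathrm{cor}_{L/k}(\nu,\nu').
\end{equation}
Over a local field the right side is the Tate pairing, for which $K_f(k)$ is its own annihilator.

\section{Orbits over arithmetic bases}
In this section $f$ is separable and $e\neq0$.

\subsection{The $p$-adics}
\begin{Lemma}\label{integral}
Let $f\in\Z_p[x]$.
\begin{enumerate}
\item[(a)] If $p$ is odd, every soluble $H(\Q_p)$-orbit with polynomial $f$ meets $W(\Z_p)$.
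\item[(b)] There is an integer $\kappa=\kappa(n)\ge0$ such that, for $p=2$, every orbit with polynomial $f$ meets $2^{-\kappa}W(\Z_2)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Part (a) is \cite[Theorem 6.3]{Sh}. For (b), let $A$ lie in the orbit and identify $\Q_2^n$ with $L$. Choose a fractional $\mathcal O_L$-ideal $\Lambda$ with $2\Lambda^\vee\subset\Lambda\subset\Lambda^\vee$. The form is integral on $\Lambda$, and also on $A\Lambda$, because $\gamma\Lambda\subset\Lambda$. Fix a lattice $M$ that is maximal among those on which $\la v,v\ra\in\Z_2$. All such lattices are isometric \cite[91:2]{OM}. After acting by $H(\Q_2)$ we may thus assume $\Lambda\subset M$ and $A\Lambda\subset M$. The discriminant of $\Lambda$ divides $2^n$, so $[M:\Lambda]$ is bounded, and hence so is the denominator of $A$.
\end{proof}

Applying (b) to $2^{-\kappa}A$, we see that every $H(\Q_2)$-orbit with polynomial $f$ meets $W(\Z_2)$ provided that
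\begin{equation}\label{two}
4^{\kappa i}\mid a_i\quad(0<i<n),\qquad 2^{\kappa n}\mid e.
\end{equation}

Let $\ind(f)$ be the index in $\mathcal O_L$ of the order generated by $\gamma$. For odd $p$, let $U_p\subset H^1(\Q_p,\Delta)$ be the group of classes of units of $\mathcal O_L$. It is its own annihilator. Indeed, this holds for the units in $L^\times/L^{\times2}$, and as $n$ is odd, that group is the orthogonal sum of $H^1(\Q_p,\Delta)$ and $\Q_p^\times/\Q_p^{\times2}$, compatibly with units.

For $A\in W_e(\Z_p)$, let $m_p(A)$ be the number of $h\in H(\Z_p)\backslash H(\Q_p)$ with $hA\in W(\Z_p)$. Equivalently, it is the number of pairs $(\Lambda_1,\Lambda_2)$ of lattices isometric to $\Z_p^n$ with $A\Lambda_1\subset\Lambda_2$. For such a pair $A^*\Lambda_2\subset\Lambda_1$. So $\Lambda_1$ is stable under $\gamma_A$, and $\Lambda_2$ under $\gamma_{A^*}$.

\begin{Lemma}\label{maximal}
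Let $p$ be odd, $A\in W_e(\Z_p)$ and $f=f_A$.
\begin{enumerate}
\item[(a)] If $p\nmid\ind(f)$, then $K_f(\Q_p)=U_p$, $A$ is soluble, and $m_p(A)=1$.
\item[(b)] If $p\nmid e$, then $\Lambda_1$ is a cyclic $\Z_p[\gamma]$-module for at most $2^n$ of the pairs $(\Lambda_1,\Lambda_2)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
In (a), a $\gamma$-stable lattice that is self-dual for $Q_\nu$ is a fractional ideal $I$ with $\nu I^2=\mathcal O_L$. It exists exactly when $\nu\in U_p$, and it is then unique. Thus $\Lambda_1$ and $\Lambda_2$ are unique, and the class of $A$ lies in $U_p$. Lemma \ref{integral}(a) also gives $K_f(\Q_p)\subset U_p$. Both groups are their own annihilators, so they are equal.

In (b) we have $\Lambda_2=A\Lambda_1$. Two cyclic self-dual lattices differ by some $u\in L^\times$ with $u^2\in\Z_p[\gamma]^\times$, so they are counted by the 2-torsion of $\mathcal O_L^\times/\Z_p[\gamma]^\times$. The prime-to-$p$ part of this group is generated by at most $n$ elements.
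\end{proof}

\begin{Lemma}\label{constant}
There is a constant $C=C(n)$ with the following property, for all $p$. Let $A,A'\in W_e(\Z_p)$, put $d=v_p(\Disc f_A)$, and suppose $A'\equiv A\pmod{p^{C(d+1)}}$. Then $m_p(A')=m_p(A)$, and $A'$ is soluble if and only if $A$ is.
\end{Lemma}
\begin{proof}
Note that $v_p(\Disc f_{A'})=d$. Let $\Lambda,\Lambda'$ be self-dual $\gamma_A$-stable lattices, and let $u\in\Lambda$, $u'\in\Lambda'$. Over $\overline\Q_p$, let $\epsilon_i$ be the orthogonal projections onto the eigenlines of $\gamma_A$. Each $p^d\epsilon_i$ is a polynomial in $\gamma_A$ with integral coefficients, and
\[
\la u,\epsilon_iu'\ra^2=\la u,\epsilon_iu\ra\la u',\epsilon_iu'\ra.
\]
Hence $p^d\la u,u'\ra$ is integral, so $p^d\Lambda'\subset\Lambda$. All lattices counted by $m_p(A)$ or $m_p(A')$ therefore lie between $p^d\Z_p^n$ and $p^{-d}\Z_p^n$. For these, the condition $A\Lambda_1\subset\Lambda_2$ depends only on $A$ modulo $p^{2d}$.

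On each standard chart of the Grassmannian, the scheme of Proposition \ref{param}(c) is cut out by $m(m+1)$ equations in $m(m+2)$ variables, with coefficients in $\Z[W]$. By smoothness and the Nullstellensatz, the ideal generated by the equations and their maximal Jacobian minors contains $c\,(\Disc f_A)^t$ for some fixed positive integers $c,t$. A $\Q_p$-point is a $\Z_p$-point of some chart, and there some minor has valuation $O(d+1)$. Hensel's lemma now carries points from $A$ to $A'$, and from $A'$ to $A$.
\end{proof}

\subsection{The real numbers}
Fix an admissible box. From now on, implied constants and the positive constants $c,C$ are independent of the box, and in particular of $e$. Put $\LL=\log\log V$. Log-concavity gives $X_i\ge V^{1/n^2}$ for $0<i<n$, and $e\le V$. Using operator norms, define
\[
\RR(R)=\{A\in W_e(\R):\|\wedge^kA\|\le RX_k^{1/2}\text{ for }0<k<n\}.
\]
We write $\RR$ for $\RR(R)$ when $R$ is a constant, which may increase from line to line. A semialgebraic set has \emph{bounded complexity} if it is defined using boundedly many polynomials of bounded degree, with arbitrary real coefficients. Haar measures on the groups $H(\Q_v)$ come from a fixed invariant top form over $\Q$.

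\begin{Lemma}\label{real}
There is a function $\phi_\infty\geq0$ on $W_e(\R)$ such that $\int_{H(\R)}\phi_\infty(h^{-1}A)\,dh$ equals $1$ if $f_A$ is separable, $|a_i|\le X_i$ for all $i$, and $A$ is soluble, and equals $0$ otherwise. It is a linear combination, with bounded coefficients, of boundedly many characteristic functions of subsets of $\RR$ of bounded complexity.
\end{Lemma}
\begin{proof}
We first show that every such orbit meets $\RR$. Given $k$, log-concavity provides $t>0$ with $X_i\le X_kt^{i-k}$ for all $i$. The Mahler measure of $t^{-n}f(tx)$ is then $O(X_kt^{-k})$, so any product of $k$ roots of $f$ is $O(X_k)$.

Decompose $\R^n$ into orthogonal lines and planes according to the real factors of $f$. Their images under $A$ are again orthogonal. Identify each line with $(\R,\pm u^2)$ and each plane with $(\mathbb C,\mathrm{Re}\,u^2)$. On each summand, $A$ becomes multiplication by a number of absolute value $|\gamma_i|^{1/2}$, where $\gamma_i$ is the corresponding root. Modulo $H(\R)$ there are finitely many such identifications, so the orbit meets $\RR$.

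By semialgebraic choice, with the $X_i$ and $e$ as parameters, there is a set $\mathcal D\subset\RR$ of bounded complexity containing exactly one point of each of these orbits. Fix a nonempty bounded open semialgebraic set $\Omega\subset H(\R)$, and take
\[
\phi_\infty(A)=\frac{\#\{h\in\Omega:h^{-1}A\in\mathcal D\}}{\Vol(\Omega)\,\#\Delta(\R)}.\qedhere
\]
\end{proof}

\subsection{Orbits over $\Q$ and $\Z$}
An indefinite unimodular lattice of odd rank is determined by its signature, so $\SO_n$ and $H$ have class number one. Hence integral representatives of a rational orbit may be prescribed prime by prime.

\begin{Definition}
An element $A\in W_e(\Z)$ is \emph{irreducible} if $f_A$ is separable and $A$ is not distinguished over $\Q$. It is \emph{degenerate at $p$} if $1,\gamma_A,\dots,\gamma_A^{n-1}$ are linearly dependent modulo $p$, or if $p$ divides both $e$ and $\Disc f_A$.
\end{Definition}

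The first alternative says that $\Z_p^n$ is not a cyclic $\Z_p[\gamma_A]$-module.

\begin{Proposition}\label{switch}
Let $f$ be as in \eqref{curve} and \eqref{two}, and let $p\nmid2e$ divide $\ind(f)$. Then at least $4^{-n-1}\#\Sel_2(J_f)$ of the $H(\Q)$-orbits with polynomial $f$ contain an irreducible element of $W_e(\Z)$ that is soluble over $\R$ and degenerate at $p$.
\end{Proposition}
\begin{proof}
Let $\mathfrak d$ be the different of $L_p=L\otimes\Q_p$, and let $\xi$ generate $f'(\gamma)\mathfrak d^{-1}$. Its norm has valuation $2v_p(\ind f)$. As $n$ is odd, we can multiply $\xi$ by an element of $\Z_p^\times$ to make this norm a square. For each $\nu\in\xi U_p$, some fractional $\mathcal O_{L_p}$-ideal is self-dual for $Q_\nu$. So $\qq$ vanishes on $\xi U_p$. This coset is stable under multiplication by the unit $-\gamma$. By \eqref{polar}, the Tate pairing of $\xi$ with any $s\in U_p$ equals $\qq(s)$.

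Let $\mathcal G\subset H^1(\Q,\Delta)$ consist of the classes lying in $K_f(\Q_v)$ for all $v\ne2,p$. Let $\mathcal G_0$ be the subgroup of those lying in $U_p$ at $p$, and $\Theta\subset\mathcal G$ the set of those lying in $\xi U_p$. By Poitou--Tate duality, the image $\mathcal Y$ of $\mathcal G$ in $H^1(\Q_2,\Delta)\times H^1(\Q_p,\Delta)$ is its own annihilator. Consequently $\Theta$ is nonempty if and only if $(1,\xi)$ annihilates $\mathcal Y\cap(1\times U_p)$. If $s\in\mathcal G$ is trivial at 2, then $\qq(s)$ vanishes at all places other than $p$, and so at $p$ by reciprocity. Thus $\Theta$ is nonempty, and is a coset of $\mathcal G_0$. We have
\[
\#\mathcal G_0\ge\frac{\#\mathcal Y}{[H^1(\Q_p,\Delta):U_p]}=\#K_f(\Q_2)\ge2^m\ge4,
\]
and also $\#\mathcal G_0\ge4^{-n}\#\Sel_2(J_f)$, because $\#H^1(\Q_p,\Delta)\le4^n$. So at least half of the classes in $\Theta$ differ from $1$ and $-\gamma$.

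For $\nu\in\Theta$, the forms $Q_\nu$ and $Q_{-\gamma\nu}$ are split at every place except possibly 2. By reciprocity and Hasse--Minkowski they are split over $\Q$, so $\nu$ gives a rational orbit. It has integral representatives away from $p$, by Lemma \ref{integral} and \eqref{two}. At $p$, take $\Lambda_1$ to be the self-dual $\mathcal O_{L_p}$-ideal and $\Lambda_2=A\Lambda_1$. Since $\mathcal O_{L_p}\ne\Z_p[\gamma]$, the module $\Lambda_1$ is not cyclic, and the representative is degenerate at $p$.
\end{proof}

\section{Counting integral orbits}
Let $\psi:W_e(\Z)\to[0,1]$ be $H(\Z)$-invariant. Let $\NN(\psi)$ be the sum of $\psi(A)/\#\mathrm{Stab}_{H(\Z)}(A)$ over the irreducible $H(\Z)$-orbits that are soluble over $\R$ and have $|a_i|\le X_i$. If $\Fu$ is a fundamental domain for $H(\Z)\backslash H(\R)$, unfolding gives
\begin{equation}\label{unfold}
\NN(\psi)=\int_\Fu\ \sum_{A\in W_e(\Z)^{\mathrm{irr}}}\psi(A)\,\phi_\infty(h^{-1}A)\,dh .
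\end{equation}

Let $\mathcal C$ be the cone of $x\in\R^n$ with $x_1\ge\dots\ge x_n$ and $x_{n+1-i}=-x_i$. Put $|x|=x_1+\dots+x_m$, $t_x=\mathrm{diag}(\exp x_i)$ and $\rho=(m,m-1,\dots,-m)$. We choose $\Fu$ inside a Siegel set, as in \cite[\S7.1]{Sh}. Every $h\in\Fu$ is then $(t_y,t_x)$ multiplied on the right by a bounded element, with $x,y\in\mathcal C$. In these coordinates Haar measure is
\begin{equation}\label{haar}
\ll\exp\big(|x|+|y|-\rho\cdot x-\rho\cdot y\big)\,dx\,dy .
\end{equation}
In particular, the part of $\Fu$ with $\|h\|>R$ has volume $O(R^{-c})$.

\subsection{Matrices of determinant $e$}
Let $\mu_v$ be the measure on $W_e(\Q_v)$ given by the form $dA/d(\det A)$, and let $\mf=\prod_p\mu_p$ on $W_e(\widehat\Z)$. These measures are invariant under $\SL_n$ on both sides. In the Cartan coordinates $r_k=\|\wedge^kA\|$ we have $\mu_\infty\ll\prod_{0<k<n}r_k\,dr_k$, so $\mu_\infty(\RR(R))\ll R^{2n}V$ for $R\ge1$.

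Each coset $A\SL_n(\Z_p)$ has measure $|e|_p^{n-1}\prod_{i=2}^n(1-p^{-i})$. By Hermite normal form, the cosets with diagonal $(p^{k_1},\dots,p^{k_n})$, up to units, have total measure
\begin{equation}\label{hermite}
p^{-\sum_{i<n}(n-i)k_i}\prod_{i=2}^n(1-p^{-i}).
\end{equation}
So $\mu_p(W_e(\Z_p))$ is at most 1 if $p\nmid e$, and at most $(1-1/p)^{-1}$ if $p\mid e$. Hence $\mf$ has mass $O(\LL)$, and $W_e(\Z)$ is a union of $O(e^{n-1}\LL)$ cosets $A\SL_n(\Z)$.

\begin{Lemma}\label{trivial}
For all $g\in\SL_n(\R)$ and $R\ge1$ we have $\#(W_e(\Z)\cap g\RR(R))\ll R^{2n}V\LL$. For odd $p\mid e$, the number of $A\in W_e(\Z)\cap\RR$ such that $S_A$ has corank at least $2$ modulo $p$ is $O(V\LL/p)$.
\end{Lemma}
\begin{proof}
Let $U$ be a small fixed neighbourhood of 1 in $\SL_n(\R)$. As $A$ runs through a coset $A_0\SL_n(\Z)$, the sets $AU$ are disjoint and have measure $\asymp e^{n-1}$. So the coset has $O(R^{2n}Ve^{1-n})$ elements in $g\RR(R)$. This gives the first assertion.

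By \eqref{hermite}, $A$ has corank at least 2 modulo $p$ for a proportion $O(1/p)$ of the cosets. Over the remaining cosets, the image of $A$ modulo $p$ is uniformly distributed among hyperplanes. For these, $S_A$ has corank at least 2 only if the form is singular on the hyperplane, which has probability $O(1/p)$.
\end{proof}

We use mixing in the following form. Let $G=\SL_n(\R)$, let $\Gamma\subset\SL_n(\Z)$ be the principal congruence subgroup of level $q$, and write $\bar A=e^{-1/n}A$. For $a\in W_e(\Z)$, let $r(a)$ be the ratio of the largest and smallest elementary divisors of $a$. Write $\Gamma a\Gamma$ as a union of $\deg(a)$ cosets $\Gamma a_i$, and put $T_a\Phi(z)=\deg(a)^{-1}\sum_i\Phi(\bar a_iz)$. Then, for smooth compactly supported $\Phi_1,\Phi_2$ and a Sobolev norm $\|\cdot\|_*$ of fixed order,
\begin{equation}\label{mixing}
\int_{\Gamma\backslash G}T_a\Phi_1(zg^{-1})\,\Phi_2(z)\,dz=\frac{\int\Phi_1\int\Phi_2}{\Vol(\Gamma\backslash G)}+O\Big(q^C\|\Phi_1\|_*\|\Phi_2\|_*\,(r(a)\|g\|)^{-c}\Big).
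\end{equation}
The constants depend only on $n\ge3$. This is the product over all places of Oh's uniform bounds for matrix coefficients of $\GL_n(\Q_v)$ \cite[Theorem 1.1]{Oh}; see \cite{COU} and \cite[\S3]{GMO}. The factor $q^C$ bounds the dimension of the span of the $\GL_n(\widehat\Z)$-translates of a vector of level $q$.

\begin{Proposition}\label{equi}
There is $\eta>0$ with the following property. Let $\cS\subset\RR$ have bounded complexity, let $h\in H(\R)$ satisfy $\|h\|\le V^\eta$, and let $\psi:W_e(\widehat\Z)\to[0,1]$ be defined modulo some $q\le V^\eta$. Then
\[
\sum_{A\in W_e(\Z)\cap h\cS}\psi(A)=\mu_\infty(\cS)\,\mf(\psi)+O(V^{1-\eta}).
\]
\end{Proposition}
\begin{proof}
Let $\chi\ge0$ be a bump function of integral 1 on the $\varepsilon$-ball $U_\varepsilon$ about 1 in $G$. Put $\Phi_i(z)=\sum_{g\in\Gamma}\chi(h_i^{-1}gz)$, so that $\|\Phi_i\|_*\ll(\|h\|/\varepsilon)^C$. For measurable $\cS'\subset\RR$, unfolding gives
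\[
\sum_{A\in\Gamma a\Gamma}\iint\chi(u_1)\chi(u_2)1_{\cS'}(u_1^{-1}h_1^{-1}Ah_2u_2)\,du_1du_2
=\deg(a)\int_{\bar\cS'}\int_{\Gamma\backslash G}T_a\Phi_1(zg^{-1})\Phi_2(z)\,dz\,dg .
\]
Multiply by $\psi(a)$, sum over the double cosets, and apply \eqref{mixing}. The main term is $\mu_\infty(\cS')\mf(\psi)$, by strong approximation and because $\SL_n$ has Tamagawa number 1. The pairs $(a,g)$, weighted by $\deg(a)\,dg$, have total mass $O(q^CV\LL)$. Those with $r(a)\|g\|\le R$ have mass $O((qR)^C)$, since $a$ is then a scalar multiple of an integral matrix of determinant at most $R^n$. Taking $R$ to be a small power of $V$, we find that the error is $O((q\|h\|/\varepsilon)^CV^{1-c})$.

The required sum lies between the smoothed sums for $\cS'=\bigcap u_1\cS u_2$ and $\cS'=\bigcup u_1\cS u_2$, where $u_1,u_2\in U_\varepsilon$. We claim that the difference $\cS''$ of these two sets has measure $O(\varepsilon V)$. The boundary of $\cS$ lies in a proper subvariety $Z\subset W_e$ of bounded degree. Fix $A$ and a ball $\Omega\subset G^2$. The $(g_1,g_2)\in\Omega$ with $g_1Ag_2\in\cS''$ lie within $O(\varepsilon)$ of the proper subvariety $\{g_1Ag_2\in Z\}$. This has bounded degree, so they have measure $O(\varepsilon)$, uniformly in $A$ \cite{Wo}. Integrating over $A$ in an enlarged $\RR$ proves the claim. Now take $\varepsilon=V^{-2\eta}$ with $\eta$ small.
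\end{proof}

Let $\PP$ be the set of primes $\ell\nmid e$ with $(\log V)^2<\ell\le\exp((\log V)^{1/3})$. As $e$ has $O(\log V)$ prime factors, $\sum_{\ell\in\PP}1/\ell\sim\LL/3$.

\begin{Lemma}\label{moment}
For each $\ell\in\PP$, let $\Omega_\ell\subset W_e(\Z/\ell^2)$ have density $\theta_\ell\ge1/(2\ell)$. Let $\|h\|\le V^\eta$. For every $r$, the number of $A\in W_e(\Z)\cap h\RR$ that lie in fewer than $\LL^{1/2}$ of the $\Omega_\ell$ is $O_r(V\LL^{-r})$.
\end{Lemma}
\begin{proof}
Put $\theta=\sum\theta_\ell\gg\LL$. Expand $\sum_A(\sum_\ell1_{\Omega_\ell}(A)-\theta)^{2s}$ for a fixed $s$. There are $V^{o(1)}$ terms, each of modulus $V^{o(1)}$. By Proposition \ref{equi}, up to an error $O(V^{1-\eta/2})$, the sum is $O(V\LL)$ times the corresponding moment for independent events. That moment is $O_s(\theta^s)$. The number in question is thus $O_s(V\LL\theta^{-s})$.
\end{proof}

\subsection{The cusp}
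Let $P\subset\GL_n$ be the upper triangular group and $N$ its unipotent radical. We identify a permutation $w$ with the matrix sending the $i$th basis vector to the $w(i)$th. Given $w$ and $x,y\in\mathcal C$, put $\zeta_i=x_i-y_{w(i)}$. Let $\pi_k$ be the sum of the $k$ largest $\zeta_i$, and put
\[
\Pi_w(x,y)=\pi_1+\dots+\pi_{n-1}.
\]
Since $\sum\zeta_i=0$, this is the scalar product of $\rho$ with the decreasing rearrangement of $\zeta$.

\begin{Lemma}\label{cell}
For $x,y\in\mathcal C$, the number of $A\in W_e(\Z)\cap P(\Q)wP(\Q)$ lying in $t_y\RR t_x^{-1}$ is
\[
\ll_\varepsilon V^{1+\varepsilon}\exp\big(\rho\cdot x+\rho\cdot y-\Pi_w(x,y)\big).
\]
\end{Lemma}
\begin{proof}
Let $\varphi$ be the characteristic function of the set of $g\in\GL_n(\A)$ whose finite part is integral with determinant in $e\widehat\Z^\times$, and which satisfy $C^{-1}e\le|\det g_\infty|\le Ce$ and $\|\wedge^kg_\infty\|\le CX_k^{1/2}$ for $0<k<n$. Here $C$ is a large constant. The function $\varphi$ is bi-invariant under the standard maximal compact subgroup $K$, and its integral is $O(V\LL)$.

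For $\lambda\in\R^n$, define $I_\lambda(u\,\mathrm{diag}(d_i)\,k)=\prod|d_i|^{\lambda_i+\rho_i}$ in Iwasawa coordinates. Then
\[
\int_{\GL_n(\A)}I_\lambda(b)\varphi(b^{-1}g)\,db=\widehat\varphi(\lambda)I_\lambda(g),
\]
where the spherical transform $\widehat\varphi(\lambda)$ is symmetric in the $\lambda_i$. We have $I_{-\rho}=1$. When $\varphi(b^{-1})\neq0$, the Iwasawa coordinates of $b$ satisfy $|d_i|^{\pm1}\ll V^C$. Hence $\widehat\varphi(\lambda)\ll V^{1+O(\varepsilon)}$ for $\lambda=-(1+\varepsilon)\rho$, and so for every permutation of this vector.

Let $N_0$ be the standard fundamental domain for $N(\Q)\backslash N(\A)$, with real entries in $[0,1)$ and integral finite entries. Put $\mathfrak B=N_0t_yD_0K$, where $D_0$ is a small fixed neighbourhood of 1 among the real diagonal matrices. This set has measure $\asymp\exp(-2\rho\cdot y)$. Its $P(\Q)$-translates overlap boundedly, and $I_\lambda\asymp\exp((\lambda+\rho)\cdot y)$ on all of them. The real parts of $t_y^{-1}N_0t_y$ and $t_x^{-1}N_0t_x$ are bounded. So each $A$ to be counted satisfies $\varphi(b^{-1}Aut_x)=1$ for all $b\in\mathfrak B$ and $u\in N_0$. Integrating over $b$ and $u$, and unfolding the sum over $P(\Q)$, we bound the count by a constant times
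\[
\exp((\rho-\lambda)\cdot y)\ \widehat\varphi(\lambda)\int_{N_0}\ \sum_{g\in P(\Q)\backslash P(\Q)wP(\Q)}I_\lambda(gut_x)\,du .
\]
By the Gindikin--Karpelevich formula \cite{La}, the last integral equals
\[
\exp\Big(\rho\cdot x+\sum_i\lambda_{w(i)}x_i\Big)\prod_{i<j,\ w(i)>w(j)}\frac{\xi(\lambda_{w(j)}-\lambda_{w(i)})}{\xi(\lambda_{w(j)}-\lambda_{w(i)}+1)},
\]
provided that all the differences $\lambda_{w(j)}-\lambda_{w(i)}$ in the product exceed 1. Here $\xi$ is the Riemann zeta function multiplied by its gamma factor.

Order the indices by decreasing $\zeta_i$, breaking ties by increasing $i$. In this order, give $\lambda_{w(i)}$ the values $(1+\varepsilon)(-m),\dots,(1+\varepsilon)m$. If $i<j$ and $w(i)>w(j)$, then $\zeta_i\ge\zeta_j$, so $i$ precedes $j$ and the condition holds. Finally, $\sum_i\lambda_{w(i)}\zeta_i=-(1+\varepsilon)\Pi_w(x,y)\le-\Pi_w(x,y)$.
\end{proof}

Write $[k]=\{1,\dots,k\}$.

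\begin{Lemma}\label{red}
If $P(\Q)wP(\Q)$ contains an irreducible element of $W_e(\Z)$, then
\begin{enumerate}
\item[(i)] $w$ preserves neither $[m]$ nor $[m+1]$;
\item[(ii)] there is no $k$ with $1\le k\le m$ such that $w$ preserves both $[k]$ and $[n-k]$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $Y_k$ be the span of the first $k$ basis vectors, so that $Y_k^\perp=Y_{n-k}$. If $w$ preserves $[k]$, then every $A$ in the cell preserves $Y_k$, and $A^*$ preserves $Y_{n-k}$. If (i) fails, $A$ or $A^*$ preserves $Y_m$, and Proposition \ref{param}(b) shows that $A$ is not irreducible. If (ii) fails, $\gamma_A$ preserves $Y_k$ and so has an isotropic eigenvector over $\overline\Q$. A self-adjoint operator with distinct eigenvalues has none.
\end{proof}

\begin{Lemma}\label{perm}
There is $c>0$ such that $\Pi_w(x,y)\ge(1+c)(|x|+|y|)$ for all $x,y\in\mathcal C$ and all $w$ satisfying (i) and (ii).
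\end{Lemma}
\begin{proof}
By homogeneity and compactness, it suffices to prove $\Pi_w(x,y)>|x|+|y|$ for $(x,y)\ne0$. List $x_1,\dots,x_m,y_1,\dots,y_m$ as $z_1\le\dots\le z_{n-1}$, and list $\pi_1,\dots,\pi_{n-1}$ as $\pi_{(1)}\le\dots\le\pi_{(n-1)}$. We show that $\pi_{(r)}\ge z_r$ for all $r$, with at least one strict inequality. Note that $\pi_k$ is concave in $k$, and $\pi_0=\pi_n=0$.

For $\zeta_i\ne0$, let $I_i\subset[0,\infty)$ be the image, under the absolute value, of the closed segment joining $x_i$ to $y_{w(i)}$. It has length at most $|\zeta_i|$. Call it positive or negative according to the sign of $\zeta_i$.

We claim that the positive intervals cover $[0,z_{n-1}]$. Take $\tau\in(0,z_{n-1})$ different from all the $z_r$. Put $k=\#\{i:x_i>\tau\}$ and $k'=\#\{i:y_i>\tau\}$; these are not both zero. If no positive interval contains $\tau$, then comparison with $\tau$ gives $w[k]\subset[k']$, and comparison with $-\tau$ gives $w[n-k]\subset[n-k']$. So $k=k'$, contradicting (ii). In the same way the negative intervals cover $[0,z_{n-1}]$.

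Suppose $z_r>0$. Take minimal covers of $[0,z_r]$ by $a$ positive intervals and by $b$ negative intervals. In a minimal cover, all left endpoints but the first, and all right endpoints but the last, lie in $(0,z_r)$. This gives $2(a-1)+2(b-1)$ endpoints, which are the absolute values of different coordinates of $(x,y)\in\R^{2n}$. At most $2(r-1)$ coordinates have absolute value in $(0,z_r)$. Hence $a+b\le r+1$. Adding lengths gives $\pi_a\ge z_r$ and $\pi_{n-b}\ge z_r$. By concavity, $\pi_k\ge z_r$ for all $a\le k\le n-b$, and there are at least $n-r$ such $k$. Thus $\pi_{(r)}\ge z_r$. This also holds when $z_r=0$.

It remains to find a strict inequality. The covering shows that $\zeta\neq0$, so $\pi_{(1)}>0$, and we are done if $z_1=0$. Otherwise put $\theta=x_m+y_m>z_2$. If $w(i)\ge m+2$ for some $i\le m$, then $\pi_1\ge\theta$. If not, (i) forces $w^{-1}(m+1)\le m$ and $w(m+1)\ge m+2$, and so $\pi_2\ge\theta$. Symmetrically, either $\pi_{n-1}\ge\theta$, or else $w^{-1}(m+1)\ge m+2$ and $\pi_{n-2}\ge\theta$. The two second alternatives exclude each other. By concavity at least $n-2$ of the $\pi_k$ are at least $\theta$, so $\pi_{(2)}>z_2$.
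\end{proof}

Combining the three lemmas with \eqref{haar}, and using $\|h\|\ll\exp(|x|+|y|)$, we obtain

\begin{Proposition}\label{cusp}
For $R\ge1$ we have
\[
\int_{h\in\Fu,\ \|h\|>R}\#(W_e(\Z)^{\mathrm{irr}}\cap h\RR)\,dh\ll_\varepsilon V^{1+\varepsilon}R^{-c}.
\]
\end{Proposition}

\subsection{Congruence conditions}
Put $c_\infty=\Vol(\Fu)\mu_\infty(\phi_\infty)$. This is $O(V)$.

\begin{Theorem}\label{count}
There is $\eta'\in(0,\eta]$ such that, for every $H(\Z)$-invariant $\psi:W_e(\widehat\Z)\to[0,1]$ defined modulo some $q\le V^\eta$,
\[
\NN(\psi)\le c_\infty\mf(\psi)+O(V^{1-\eta'})\qquad\text{and}\qquad\NN(\psi)=c_\infty\mf(\psi)+o(V),
\]
uniformly in $\psi$. The orbits for which $f_A$ factors over $\Q$ contribute $o(V)$.
\end{Theorem}
\begin{proof}
In \eqref{unfold}, apply Proposition \ref{cusp} for $\|h\|>V^\eta$ and Proposition \ref{equi} for $\|h\|\le V^\eta$. This gives the upper bound. For the other assertions, it suffices to show that when $\|h\|\le V^\eta$, only $o(V)$ elements of $W_e(\Z)\cap h\RR$ are distinguished or have a polynomial that factors.

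Let $\ell\in\PP$. Each $H(\F_\ell)$-orbit with separable polynomial has $\gg\ell^{n^2-n}$ elements, while $\#W_e(\F_\ell)\le\ell^{n^2-1}$. Counting elements of $\F_{\ell^n}$ of given norm shows that $\gg\ell^{n-1}$ polynomials with constant term $e^2$ are irreducible. Also $\gg\ell^{n-1}$ of them split into distinct linear factors. Each of the latter has $2^{n-1}>2$ orbits, and so has one that is not distinguished. Thus a proportion $\gg1$ of $W_e(\F_\ell)$ has irreducible polynomial, and a proportion $\gg1$ has separable polynomial and is not distinguished. If $f_A$ factors, then $A$ avoids the first set for all $\ell$. If $A$ is distinguished, it avoids the second set for all $\ell$, by Proposition \ref{param}(b). Apply Lemma \ref{moment}.
\end{proof}

\section{Large primes}
Degeneracy at $p$ depends only on $S_A$, and hence only on the \emph{class} $\SO_n(\Z)A$ of $A$.

\begin{Proposition}\label{sieve}
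Fix $\delta>0$ and $r$. The number of classes in $\SO_n(\Z)\backslash W_e(\Z)$ that meet $\RR$ and are degenerate at some prime $p>V^\delta$ is $O_{\delta,r}(V\LL^{-r})$.
\end{Proposition}

The usual proof of the geometric sieve runs along lines containing many integral points of the region. In place of lines we use clusters of classes, built from small primes dividing a minor of $S_A$.

\begin{proof}
Write $S[g]=g^tSg$. Throughout the proof, $p$ denotes a prime exceeding $V^\delta$.

\emph{Step 1: reduction to one unipotent group.} In the space of symmetric matrices, degeneracy is described by two cones of codimension 2. The first consists of the matrices $tB+S_0$ with $S_0$ of corank at least 2. The second is $\det S=\Disc\det(x+BS)=0$. So there are coprime integral forms $F_1,F_2$, depending only on $n$, that vanish at $S_A$ modulo $p$ whenever $A$ is degenerate at $p$.

Let $N_j\cong\mathbb G_a^{n-1}$ be the subgroup of $\SL_n$ that adds multiples of the other columns to column $j$. Put $Z_0=\{F_1=F_2=0\}$. Let $Z_{i+1}$ be the scheme of those $S$ with $S[N_j]\subset Z_i$ for all $j$, defined over $\Z$ by equating coefficients. There is $i_0=i_0(n)$ such that, over any field, each element of $\SL_n$ is a product of $i_0$ elementary matrices. Thus $Z_0$ contains the whole $\SL_n$-orbit of any $S\in Z_{i_0}(\overline\F_p)$. Orbits of corank at most 1 have codimension 1, so such an $S$ has corank at least 2. For $S=S_A$ this forces $p\mid e$. There are at most $1/\delta$ such primes, and Lemma \ref{trivial} disposes of these $A$.

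We may therefore fix $i<i_0$ and $j$, and count the classes that are \emph{bad} in the following sense: for some $p$,
\begin{equation}\label{bad}
S_A\in Z_i(\F_p),\qquad\text{but}\qquad S_A[N_j]\not\subset Z_i\ \text{ over }\F_p .
\end{equation}
To simplify notation, take $j=n$. Write $\sigma(u)\in N_n$ for the element with coordinates $u\in\Q^{n-1}$.

\emph{Step 2: clusters.} Let $S'$ be the upper left block of $S_A$ of size $n-1$, and let $(s,s_0)$ be the last column of $S_A$. The matrix $S_A[\sigma(u)]$ has the same block $S'$, and its last column is
\[
(s+S'u,\ s_0+2s\cdot u+u^tS'u).
\]
Call $\ell\in\PP$ \emph{active} if $v_\ell(\det S')=1$. For such $\ell$ there is a unique nonzero $u\in\ell^{-1}\Z^{n-1}\cap(-\frac12,\frac12)^{n-1}$ such that $S_A[\sigma(u)]$ is integral. To see this, diagonalize $S'$ over $\Z_\ell$, with first entry $\ell\epsilon$ and the other entries units. Modulo integral vectors we need $u=(t/\ell,0,\dots,0)$ and $2s_1t+\epsilon t^2\equiv0\pmod\ell$. Here $\epsilon$ is a unit, and so is $s_1$, because $\ell\nmid\det S_A$.

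Up to sign, $\det S'=\la v,v\ra$, where $v$ is the vector of cofactors of the last column of $A$. Under $\mu_\ell$, this is a uniformly distributed primitive vector. So $\ell$ is active with probability $(1-1/\ell)(\ell^{n-1}-1)/(\ell^n-1)$, which lies between $1/(2\ell)$ and $1/\ell$. Given this, $u$ is uniformly distributed over its possible values, by invariance under $\SL_{n-1}(\Z_\ell)$. All of this depends only on $A$ modulo $\ell^2$.

Put $k=\lfloor\LL^{1/2}\rfloor$, so that $2^k=(\log V)^{o(1)}$. By Lemma \ref{moment} we may discard the $A\in\RR$ with fewer than $k$ active primes. Let $\ell_1<\dots<\ell_k$ be the smallest active primes and $\uu=(u_1,\dots,u_k)$ the corresponding vectors. There are $V^{o(1)}$ possibilities for $\uu$.

For $I\subset[k]$ put $u_I=\sum_{a\in I}u_a$. Checking one prime at a time, we see that $S_A[\sigma(u_I)]$ is integral. Consider the lattice that equals $A\sigma(u_I)\Z_\ell^n$ at $\ell=\ell_1,\dots,\ell_k$ and is standard at all other primes. It is self-dual, so some $h\in\SO_n(\Q)$ carries it to $\Z^n$. Then $A_I=hA\sigma(u_I)$ lies in $W_e(\Z)$, its class is well defined, and $S_{A_I}=S_A[\sigma(u_I)]$. These $2^k$ classes are distinct, as $\det S'\ne0$. They form the \emph{cluster} of $A$.

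Passing from $A$ to $A_I$ keeps the active primes, and changes the sign of $u_a$ exactly for $a\in I$. So $(A_I)_{I'}$ is in the class of $A_{I\triangle I'}$, and two clusters are equal or disjoint.

If $A\in\RR$, then $A_I\in\SO_n(\R)\RR(k^C)$. Integrate the first bound of Lemma \ref{trivial}, with $R=k^{C+1}$, over $g\in\SO_n(\Z)\backslash\SO_n(\R)$. After unfolding, each such class contributes $\gg1$. Hence
\begin{equation}\label{total}
\text{the clusters that meet $\RR$ contain $O(k^CV\LL)$ classes in all.}
\end{equation}

\emph{Step 3: one prime accounts for few members of a cluster.} Let $D$ bound the degrees in $u$ of the equations for $S[\sigma(u)]\in Z_i$, and put $b=(n-1)D$. A family of $2^b$ subsets of $[k]$ is \emph{shattering} if its members have distinct intersections with some set of $b$ elements. For such a family, form the matrix of values of the monomials of degree at most $D$ at the points $u_I$, treating $\uu$ as indeterminate. Its rank is the number of monomials. Indeed, we may specialize the $b$ chosen vectors $u_a$ to $D$ copies of each basis vector, and the other $u_a$ to zero. The $u_I$ then cover the grid $\{0,\dots,D\}^{n-1}$.

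Choose a nonzero maximal minor for each shattering family, and call $\uu$ \emph{generic} if none of these minors vanishes at $\uu$. There are $2^{O(k)}$ minors, of bounded degree. By the Schwartz--Zippel lemma, for given $\ell_1,\dots,\ell_k$ the proportion of $\uu$ that are not generic is at most $(\log V)^{-2+o(1)}$. The sum of $(\ell_1\cdots\ell_k)^{-1}$ over all choices of primes is at most $(\log V)^{1/3+o(1)}$. By Proposition \ref{equi}, only $O(V/\log V)$ elements $A\in\RR$ have $\uu$ not generic. We discard them.

For generic $\uu$, the minors are nonzero rational numbers of height $V^{o(1)}$, and so are units at $p$. Thus a nonzero polynomial of degree at most $D$ over $\F_p$ cannot vanish at $u_I$ for all $I$ in a shattering family. By the Sauer--Shelah lemma, it vanishes at $u_I$ for only $O(k^b)$ sets $I$. The second condition in \eqref{bad} is the same for all members of a cluster. So, for each $p$, only $O(k^b)$ members satisfy \eqref{bad}.

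\emph{Step 4: few primes occur in a cluster.} Put $M=n(n+1)/2$. The forms of degree $d$ in $S$ make up a space of dimension $\gg d^{M-1}$. Those in the ideal generated by $F_1(S[\sigma(u_I)])$ and $F_2(S[\sigma(u_I)])$ have codimension $O(d^{M-3})$. So a nonzero form $\Psi_\uu$ of degree $O(2^{k/2})$ lies in all $2^k$ of these ideals. Finding it, together with the multipliers that express it in each ideal, is a linear system in $2^{O(k)}$ unknowns. By Cramer's rule, there is a solution with $\Psi_\uu\ne0$ in integers of size at most $\exp(2^{O(k)}(\log V)^{1/3})=V^{o(1)}$. If $A_I$ satisfies \eqref{bad}, then $p\mid\Psi_\uu(S_A)$, because $Z_i\subset Z_0$.

Choose a prime $\ell\nmid e$ between $V^\eta/2$ and $V^\eta$. Modulo $\ell$, $\Psi_\uu(A^tBA)$ is a nonzero form in $A$. Being homogeneous, it does not vanish identically on the irreducible variety $W_e$ over $\overline\F_\ell$. It therefore vanishes on a proportion $O(2^{k/2}/\ell)$ of $W_e(\F_\ell)$. Apply Proposition \ref{equi} and sum over all $\uu$. We find that $\Psi_\uu(S_A)=0$ for at most $V^{1-\eta+o(1)}$ elements $A\in\RR$, and we discard these too.

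For every remaining $A$, the nonzero integer $\Psi_\uu(S_A)$ has size $V^{O(2^{k/2})}$, and so has $O_\delta(2^{k/2})$ prime factors $p>V^\delta$. By Step 3, the proportion of bad classes in the cluster of $A$ is $O_\delta(k^b2^{-k/2})$. By \eqref{total}, the number of remaining bad classes is $O_\delta(k^C2^{-k/2}V\LL)$, which is $O_{\delta,r}(V\LL^{-r})$.
\end{proof}

\begin{Corollary}\label{tail}
Fix $\delta>0$.
\begin{enumerate}
\item[(a)] The orbits that are degenerate at some $p>V^\delta$ contribute $o(V)$ to $\NN(1)$.
\item[(b)] Consider the $f$ in the box that satisfy \eqref{two} and for which $\ind(f)$ has a prime factor $p>V^\delta$ with $p\nmid e$. The sum of $\#\Sel_2(J_f)$ over these $f$ is $o(V)$.
\end{enumerate}
\end{Corollary}
\begin{proof}
Let $R$ be a large fixed power of $\LL$. By Propositions \ref{equi} and \ref{cusp}, the part of \eqref{unfold} with $\|h\|>R$ is $O(V\LL R^{-c}+V^{1-c})=o(V)$. Each orbit contributes at most 1 to the other part, and contributes only if it meets $\RR(R^C)$. This set lies in the region $\RR$ of the admissible box with sides $R^{2Ci(n-i)}X_i$, whose volume is $V\LL^{O(1)}$. Proposition \ref{sieve}, applied to that box with $\delta/2$ and a large $r$, gives (a). Part (b) follows from (a) and Proposition \ref{switch}, as stabilizers have bounded order.
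\end{proof}

\section{Selmer groups}
We now prove Theorem \ref{box}. The substitution $(a_i,X_i,e)\mapsto(4^{\kappa i}a_i,4^{\kappa i}X_i,2^{\kappa n}e)$ preserves the curves and admissibility. So we may assume that the family is cut out of the box by nonempty conditions $(a_i)\in\Sigma_p\subset\Z_p^{n-1}$, defined modulo a fixed integer, and that \eqref{two} holds throughout. Put $V_\Sigma=2^{n-1}V\prod_p\Vol(\Sigma_p)$.

\subsection{Local densities}
For $A\in W_e(\Z_p)$, put $\phi_p(A)=1/m_p(A)$ if $f_A$ is separable, $(a_i)\in\Sigma_p$, and $A$ is soluble over $\Q_p$. Put $\phi_p(A)=0$ otherwise, and let $\phi=\prod_p\phi_p$. As $H$ has class number one, the sum of $1/\#\mathrm{Stab}_{H(\Z)}$ over the integral orbits in a rational orbit is $\prod_pm_p/\#\Delta(\Q)$. Every Selmer class gives a rational orbit by Hasse--Minkowski, and that orbit has integral representatives by Lemma \ref{integral}. Hence
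\begin{equation}\label{selmer}
\NN(\phi)=\sum_f\frac{\#(\Sel_2(J_f)\setminus\{1,-\gamma\})}{\#\Delta(\Q)},
\end{equation}
where $f$ runs over the family.

For any local section $s$ of the invariants, the pullback of $dA$ under $(h,a,e)\mapsto hs(a,e)$ is $\pm\mathcal J\,dh\,da\,de$, for a constant $\mathcal J\in\Q^\times$ (\cite[\S8]{Sh}, following \cite[\S3]{BS}). Dividing by $de$ gives the same change of variables on $W_e$. There are $\#K_f(\Q_v)=|2|_v^{-m}\#\Delta(\Q_v)$ soluble orbits above each separable $f$, so
\begin{equation}\label{local}
\mu_p(\phi_p)=|2^{-m}\mathcal J|_p\Vol(H(\Z_p))\Vol(\Sigma_p),\qquad\mu_\infty(\phi_\infty)=|2^{-m}\mathcal J|\,2^{n-1}V.
\end{equation}
The Tamagawa number of $H$ is 4. Therefore
\begin{equation}\label{mass}
c_\infty\prod_p\mu_p(\phi_p)=4V_\Sigma .
\end{equation}

Let $E_p\subset W_e(\Z_p)$ consist of the $A$ such that $f_A\in(p,g)^2$ for some monic $g$ that is irreducible modulo $p$. This set is defined modulo $p^2$. By Dedekind's criterion, it consists of the $A$ for which $f_A$ is inseparable or $p\mid\ind(f_A)$. For large $p$, Lemma \ref{maximal}(a) gives $\phi_p=1$ outside $E_p$. Put $\epsilon_p=p^{-2}$ if $p\nmid e$, and $\epsilon_p=p^{-1}$ if $p\mid e$.

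\begin{Lemma}\label{densities}
Uniformly in $p$ and $e$, we have $\mu_p(E_p)\ll\epsilon_p$, and $\mu_p\{A:v_p(\Disc f_A)>j\}\ll p^{-cj}$ for all $j\ge j_0(n)$.
\end{Lemma}
\begin{proof}
For the first bound we may assume that $p$ is large. If $g\not\equiv x$ has degree $d\le m$, then $f$ is uniformly distributed modulo $(p,g)^2$ as the $a_i$ vary. It thus lies in this ideal with probability $p^{-3d}$. The case $g=x$ requires $p\mid e$ and $p\mid a_{n-1}$. So the $(a_i)$ with $p\nmid\ind(f)$ have measure $1-O(\epsilon_p)$. Apply \eqref{local} to this set. As $\Vol(H(\Z_p))=1-O(p^{-2})$, the complement of $E_p$ has measure $1-O(\epsilon_p)$. The total measure is at most $1+O(\epsilon_p)$.

For the second bound, let $d_1\mid\dots\mid d_n$ be the elementary divisors of $A$, scaled to have product $e$, and put $b=v_p(d_1\cdots d_{n-1})$. In the notation of \eqref{hermite}, $b\le k_1+\dots+k_{n-1}$. Hence $\mu_p\{b\ge t\}\ll p^{-t/2}$.

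Recall that a polynomial of bounded degree in boundedly many variables over $\Z_p$, with a unit coefficient, is divisible by $p^t$ on a set of measure $O(p^{-ct})$. (Factor it in one variable, and induct.) The lattice $\Z^n$ has an orthogonal basis. In that basis, $\SL_n(\Z_p)A\SL_n(\Z_p)$ contains $\mathrm{diag}(u_id_i)$ for all units $u_i$ with product 1, and the corresponding roots are $-u_i^2d_i^2$. We can choose the units so that $u_i^2-u_l^2(d_l/d_i)^2$ has bounded valuation for all $i<l$. The discriminant then has valuation at most $C(b+1)$.

A fixed product of elementary matrices defines a surjective polynomial map $g:\Z_p^s\to\SL_n(\Z_p)$. So the polynomial $(z,z')\mapsto\Disc f_{g(z)Ag(z')}$ has a coefficient of valuation at most $C(b+1)$. If $C(b+1)\le j/2$, its value has valuation greater than $j$ with probability $O(p^{-cj})$. Averaging over these $A$ and using the invariance of $\mu_p$ bounds their contribution. The other $A$ have measure $O(p^{-cj})$.
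\end{proof}

\subsection{Average size of the 2-Selmer group}
\begin{proof}[Proof of Theorem \ref{box}]
Put $p_0=\LL^{-1/2}\log V$. Then
\begin{equation}\label{small}
\sum_{p>p_0}\epsilon_p\ll\frac1{p_0}+\frac{\log e}{p_0\log p_0}=o(1).
\end{equation}
Fix a large $j$. Where $v_p(\Disc f_A)\le j$, put $\phi_p^\pm=\phi_p$. Elsewhere put $\phi_p^-=0$ and $\phi_p^+=1$. By Lemma \ref{constant}, the functions $\psi^\pm=\prod_{p\le p_0}\phi_p^\pm$ are defined modulo an integer of size $\exp(O(jp_0))=V^{o(1)}$. By \eqref{local}, $\mu_p(\phi_p)\gg1$. So Theorem \ref{count}, Lemma \ref{densities}, \eqref{mass} and \eqref{small} give
\begin{equation}\label{trunc}
\NN(\psi^\pm)=c_\infty\mf(\psi^\pm)+o(V)=\big(4+O(2^{-cj})+o(1)\big)V_\Sigma .
\end{equation}
Clearly $\phi\le\psi^+$. We claim that $\NN(\phi)\ge\NN(\psi^-)-o(V)$. If $\phi(A)<\psi^-(A)$, then $A\in E_p$ for some $p>p_0$. We bound the contribution of such $A$ to $\NN(\psi^-)$, taking $\delta=\eta'/3$.

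For $p_0<p\le V^\delta$, Theorem \ref{count} gives $\NN(\psi^-1_{E_p})\ll V\epsilon_p+V^{1-\eta'}$. The sum over these $p$ is $o(V)$. By Corollary \ref{tail}(a), we may also discard the $A$ that are degenerate at a prime exceeding $V^\delta$.

Consider a remaining $A$ with $\psi^-(A)\neq0$, and put $f=f_A$. Let $\mathcal T$ be the set of primes $p>V^\delta$ dividing $\ind(f)$. It is nonempty, and has $O(1)$ elements because $\Disc f\ll V^C$. None of them divides $e$, since $A$ is not degenerate there. The orbit of $A$ is soluble at every place outside $\mathcal T$. For given $f$, there are at most $4^{n\#\mathcal T}\#\Sel_2(J_f)$ such rational orbits. The remaining elements of each one contribute at most $2^{n\#\mathcal T}$ to $\NN(\psi^-)$. Indeed, $m_p\phi_p^-\le1$ for $p\le p_0$; Lemma \ref{maximal}(b) applies for $p\in\mathcal T$; and $m_p=1$ for all other $p$. By Corollary \ref{tail}(b), the total is $o(V)$. This proves the claim.

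Letting $j\to\infty$ in \eqref{trunc}, we get $\NN(\phi)=(4+o(1))V_\Sigma$. The group $\Delta(\Q)$ has bounded order, and is trivial unless $f$ factors. So \eqref{selmer} and the last part of Theorem \ref{count} give
\[
\sum_f\#(\Sel_2(J_f)\setminus\{1,-\gamma\})=(4+o(1))V_\Sigma .
\]

Finally, fix $t$, and choose $t$ large primes of size $O_t((\log V)^2)$ that do not divide $e$. Modulo each of them, a proportion $\gg1$ of the polynomials with constant term $e^2$ are products of distinct factors $x+r_i$ with $r_1$ not a square. If $f$ has such a reduction, then $f$ is separable and $-\gamma$ is not a square in $L$. Since $X_i\ge V^{1/n^2}$ and $t$ is arbitrary, these two properties hold for all but $o(V)$ integer points of the box. So the family has $(1+o(1))V_\Sigma$ members, and the classes $1$ and $-\gamma$ contribute $2+o(1)$ to the average. The average is therefore $6+o(1)$.
\end{proof}

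\begin{proof}[Proof of Theorem \ref{main}]
The box $X_i=X^{2i}$ is admissible when $1\le e\le X^n$, and has $V=X^{n(n-1)}$. Let $T(X,e)$ be the sum of $\#\Sel_2(J_f)-6$ over this box. By Theorem \ref{box}, uniformly in $e$, it is $O(X^{n(n-1)})$ for $X\ge1$ and $o(X^{n(n-1)})$ as $X\to\infty$. Each $f$ is uniquely of the form $d^{2n}g(x/d^2)$ with $d\ge1$ and $g\in\mathcal B$, and then $J_f\cong J_g$. By M\"obius inversion, the sum restricted to $\mathcal B$ is
\[
\sum_{d^n\mid e}\mu(d)\,T(X/d,e/d^n)=o(X^{n(n-1)}).
\]
The same inversion shows that the box contains $\gg X^{n(n-1)}$ elements of $\mathcal B$.
\end{proof}

\subsection{The $(1,2)$-Selmer group}
\begin{proof}[Proof of Theorem \ref{onetwo}]
Constants may now depend on $e$. The curve $y^2=xf(x)$ is isomorphic to $y^2=f^\dagger(x)$, where $f^\dagger(x)=e^{-2}x^nf(e^2/x)$. This polynomial is monic and integral, it has the root $e^2/\gamma\in L$, and $\Disc f^\dagger/\Disc f$ is a power of $e$. If $A$ has polynomial $f$ and class $\nu$, then the adjugate $A^\dagger$ of $A^*$ has polynomial $f^\dagger$ and class $-\gamma\nu$. As $-\gamma\in K_{f^\dagger}$, the class $\nu$ lies in $K_f\cap K_{f^\dagger}$ exactly when $A$ and $A^\dagger$ are both soluble.

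Repeat the proof of Theorem \ref{box}, imposing this stronger condition in $\phi_\infty$ and in the $\phi_p$. It is semialgebraic over $\R$. Lemma \ref{constant}, applied also to $A^\dagger$, shows that the truncated weights are again defined modulo an integer of size $V^{o(1)}$. If $p\nmid2e\ind(f)$, then $\gamma$ and $e^2/\gamma$ generate the same order over $\Z_p$, and $K_f(\Q_p)=U_p=K_{f^\dagger}(\Q_p)$. So the treatment of the primes $p>p_0$ is unchanged.

Each local integral in \eqref{local} is multiplied by the local average $\beta_v$ of $\#(K_f\cap K_{f^\dagger})/\#K_f$. We have $1\ll\beta_v\le1$ for all $v$, and $\beta_p=1-O(p^{-2})$. Hence the average size of $\Sel_{(1,2)}(f)$ is $2+4\prod_v\beta_v+o(1)$, and the product is bounded away from zero.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ar} J.~K.~Arason, Cohomologische Invarianten quadratischer Formen, \emph{J. Algebra} 36 (1975).
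\bibitem{Bh} M.~Bhargava, The geometric sieve and the density of squarefree values of invariant polynomials, arXiv:1402.0031.
\bibitem{BG} M.~Bhargava and B.~H.~Gross, The average size of the 2-Selmer group of Jacobians of hyperelliptic curves having a rational Weierstrass point, arXiv:1208.1007.
\bibitem{BS} M.~Bhargava and A.~Shankar, Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves, \emph{Ann. of Math.} 181 (2015).
\bibitem{BSW1} M.~Bhargava, A.~Shankar and X.~Wang, Squarefree values of polynomial discriminants I, arXiv:1611.09806.
\bibitem{BSW2} M.~Bhargava, A.~Shankar and X.~Wang, Geometry-of-numbers methods over global fields II: Coregular representations, arXiv:2604.16978.
\bibitem{BHB} T.~D.~Browning and D.~R.~Heath-Brown, The geometric sieve for quadrics, \emph{Forum Math.} 33 (2021).
\bibitem{CH} Y.~Cao and Z.~Huang, Arithmetic purity of the Hardy--Littlewood property and geometric sieve for affine quadrics, preprint, 2020.
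\bibitem{COU} L.~Clozel, H.~Oh and E.~Ullmo, Hecke operators and equidistribution of Hecke points, \emph{Invent. Math.} 144 (2001).
\bibitem{Ek} T.~Ekedahl, An infinite version of the Chinese remainder theorem, \emph{Comment. Math. Univ. St. Pauli} 40 (1991).
\bibitem{EM} A.~Eskin and C.~McMullen, Mixing, counting, and equidistribution in Lie groups, \emph{Duke Math. J.} 71 (1993).
\bibitem{GMO} A.~Gorodnik, F.~Maucourant and H.~Oh, Manin's and Peyre's conjectures on rational points and adelic mixing, arXiv:math/0601127.
\bibitem{Laga} J.~Laga, Graded Lie algebras, compactified Jacobians and arithmetic statistics, arXiv:2204.02048.
\bibitem{La} R.~P.~Langlands, \emph{Euler products}, Yale University Press, 1971.
\bibitem{Oh} H.~Oh, Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants, \emph{Duke Math. J.} 113 (2002).
\bibitem{OM} O.~T.~O'Meara, \emph{Introduction to quadratic forms}, Springer, 1963.
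\bibitem{PR} B.~Poonen and E.~Rains, Random maximal isotropic subspaces and Selmer groups, \emph{J. Amer. Math. Soc.} 25 (2012).
\bibitem{Sh} A.~N.~Shankar, 2-Selmer groups of hyperelliptic curves with two marked points, arXiv:1611.03172. We use the numbering of the 2016 version.
\bibitem{SSS} A.~Shankar, A.~Siad and A.~A.~Swaminathan, Counting integral points on symmetric varieties with applications to arithmetic statistics, arXiv:2304.01050.
\bibitem{SW} A.~Shankar and X.~Wang, Average size of the 2-Selmer group of Jacobians of monic even hyperelliptic curves, arXiv:1307.3531.
\bibitem{Wo} R.~Wongkew, Volumes of tubular neighbourhoods of real algebraic varieties, \emph{Pacific J. Math.} 159 (1993).
\end{thebibliography}
\end{document}
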